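\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{EG}[Thm]{Example}
\numberwithin{equation}{subsection}

\newcommand{\G}{{\mathbf G}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\ke}{{\varepsilon}}
\newcommand{\ot}{\otimes}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fX}{{\mathfrak X}}
\newcommand{\fY}{{\mathfrak Y}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\fE}{{\mathfrak E}}
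\newcommand{\fF}{{\mathfrak F}}
\newcommand{\fH}{{\mathfrak H}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sE}{{\mathsf E}}
\newcommand{\sK}{{\mathsf K}}
\newcommand{\sM}{{\mathsf M}}
\newcommand{\sP}{{\mathsf P}}
\newcommand{\sS}{{\mathsf S}}
\newcommand{\sa}{{\mathsf a}}
\newcommand{\sfb}{{\mathsf b}}
\newcommand{\oM}{\overline{M}}
\newcommand{\vir}{{\mathrm{vir}}}
\newcommand{\id}{{\mathrm{id}}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}
\title[Quasimap wall-crossing at $\ke=0$]{Higher genus quasimap wall-crossing at $\ke=0$ and across crepant walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The higher genus wall-crossing formulas of Ciocan-Fontanine and Kim, proved for all GIT quotients by Zhou, compare quasimap theories with $\ke>0$ and a fixed linearization. We construct a theory at $\ke=0$, where base-points may lie at nodes and markings, and prove its wall-crossing formula in every genus. The group is any reductive group, the target may be an orbifold, and no positivity is assumed. The formula is a sum over stable graphs. For proper torus quotients we then cross GIT walls: if the wall is crepant and has smooth semistable locus, the invariants at $\ke=0$ on its two sides are expansions of the same rational functions.
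\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
Let a reductive group $\G$ act on a complex affine variety $W$, and let $\theta$ be a character of $\G$. Write $X=[W^s/\G]$ and $\fX=[W/\G]$; the standing assumptions are in \S\ref{quotients}. For $0+\le\ke\le\infty$ and $2g-2+n>0$, the spaces of $\ke$-stable quasimaps give multilinear maps
$$\Omega^\ke_{g,n}=\sum_\beta q^\beta\,\Omega^\ke_{g,n,\beta}:H^{\ot n}\longrightarrow H^*(\oM_{g,n})\ot\Lambda ,$$
where $H$ is the Chen--Ruan cohomology of $X$ and $\Lambda$ is a Novikov ring. The value $\ke=\infty$ gives Gromov--Witten theory.

Stability depends only on the rational character $\ke\theta$, so $\ke$-wall-crossing compares points of one open ray in $\chi(\G)_\QQ$. We extend it to the origin and then, through the origin, to rays in other GIT chambers. At the origin, ampleness of $\omega^{\log}\ot L_\theta^{\ke}$ says that the domain is a stable curve. Base-points can then no longer be kept away from nodes and markings.

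\subsection{Wall-crossing for positive $\ke$}
Ciocan-Fontanine and Kim conjectured a higher genus wall-crossing formula for semi-positive targets in \cite{CK1}. Their main theorem proves it for semi-positive toric varieties. Complete intersections in projective space were treated in \cite{CK2,CJR}. Zhou proved the formula for all targets, orbifolds included \cite[Theorem 1.11.1]{Z}. Pushed forward by the forgetful map $f$ to $\oM_{g,n}$, his theorem reads
\begin{multline}\label{zhou}
\Omega^\ke_{g,n}(\delta_1,\dots,\delta_n)=\\
\sum_{k,\beta}\frac{q^\beta}{k!}f_*\Big([\oM_{g,n+k}(X,\beta)]^\vir\cap\prod_{i\le n}ev_i^*\delta_i\prod_{j>n}ev_j^*\mu^\ke(-\psi_j)\Big).
\end{multline}
Here $\mu^\ke(z)$ is the part of $zI_{sm}(q,z)-z$ with nonnegative powers of $z$ and with $\beta(L_\theta)\le1/\ke$, and $I_{sm}$ is the small $I$-function.

Later extensions, such as \cite{N,GZZ}, also keep base-points away from the nodes. For projective space and the quintic, Choi and Kiem \cite{ChK} constructed moduli spaces lying beyond $\ke=0+$, beginning with their $\delta=\infty$ space. They left the wall-crossing formulas for future work.

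\subsection{Results}
A base-point at a node gives rise to sheaves which are not locally free. Following Gieseker, we replace these by bundles on a chain of rational curves inserted at the node. A {\it rule} (Definition \ref{rule}) is a finite list of permitted bundles on chains. It does not depend on $\theta$, on the degree, or on the genus. For $X=\PP^N$ and the simplest rule, the resulting space $Q^0_{g,n}(X,\beta)$ is the relative Quot scheme of rank one subsheaves of $\cO^{N+1}$ on the universal stable curve.

In general the evaluation maps at $\ke=0$ take values in $\fX$, so the classes $\Omega^0_{g,n}$ have insertions from $H^*(\fX)=H^*_\G(W)$. Our main result is the following.

\begin{Thm}\label{main}
Let $(W,\G,\theta)$ be any triple as in \S\ref{quotients}.

$(i)$ Rules exist. For each rule, $Q^0_{g,n}(X,\beta)$ is a Deligne--Mumford stack, proper over the affine quotient, with a perfect obstruction theory.

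$(ii)$ Let $\sP(z):H^*(\fX)\to H\ot\Lambda[[z]]$ and $\sE(z,w)\in H^{\ot2}\ot\Lambda[[z,w]]$ be the genus zero series of \S\ref{PE}. For $2g-2+n>0$ and $\alpha_i\in H^*(\fX)$,
\begin{multline}\label{graphsum}
\Omega^0_{g,n}(\alpha_1,\dots,\alpha_n)=\\
\sum_\Gamma\frac{1}{|\Aut\Gamma|}\,\xi_{\Gamma*}\Big(\bigotimes_v\Omega^{0+}_{g_v,n_v}\Big)\Big(\bigotimes_{i}\sP(-\psi_i)\alpha_i\ot\bigotimes_e\sE(-\psi'_e,-\psi''_e)\Big).
\end{multline}
The sum is over stable graphs of genus $g$ with $n$ legs. The map $\xi_\Gamma:\prod_v\oM_{g_v,n_v}\to\oM_{g,n}$ is the gluing map, and $\psi_i,\psi'_e,\psi''_e$ are the cotangent classes on its source at the legs and half-edges.
\end{Thm}

Together, \eqref{zhou} and \eqref{graphsum} express the theory for every $\ke$ in the closed interval $[0,\infty]$ in terms of Gromov--Witten theory. Since a rule does not involve $\theta$, different linearizations can be compared directly at $\ke=0$.

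\begin{Thm}\label{crepant}
Let $\G$ be a torus and let the affine quotient be a point. Let $\theta_+,\theta_-$ lie in adjacent GIT chambers, with quotients $X_\pm$ as in \S\ref{quotients}. Let $\theta_0$ be a general point of the common wall, and let $\gamma$ be the primitive cocharacter which vanishes on the wall and is positive on $\theta_+$. Assume that $W^{ss}(\theta_0)$ is smooth and that $\gamma$ acts trivially on $\det T_W$ at its fixed points in $W^{ss}(\theta_0)$.

Then there is a rule with the following property. For every stable $(g,n)$, every $\beta$, and all $\alpha_i\in H^*_\G(W)$, the two series
$$f_\pm(x)=\sum_{k\in\ZZ}x^k\,\Omega^{0,X_\pm}_{g,n,\beta+k\gamma}(\alpha_1,\dots,\alpha_n)$$
are the Laurent expansions, at $x=0$ and at $x=\infty$ respectively, of one rational function with values in $H^*(\oM_{g,n})$.
\end{Thm}

Substituting \eqref{zhou} in \eqref{graphsum} gives a higher genus form of the crepant transformation conjecture.

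\begin{Cor}
In the situation of Theorem \ref{crepant}, the graph sums formed from the Gromov--Witten classes of $X_+$ and of $X_-$ agree in every genus after analytic continuation in $q^\gamma$.
\end{Cor}

In genus zero the crepant transformation conjecture is known for toric stacks and complete intersections in them \cite{CIJ}. Earlier higher genus results include those for compact toric orbifolds \cite{CI}, which use semisimplicity, and those for threefold flops and simple flops \cite{LR,ILLW}. Theorem \ref{crepant} needs no semisimplicity. It applies, for example, to the orbifold octic in $\PP(1,1,2,2,2)$ and its crepant resolution, with $W\subset\CC^6$ given by $x_6^4(x_1^8+x_2^8)+x_3^4+x_4^4+x_5^4=0$.

Theorem \ref{main} is proved in \S\S2--4 and Theorem \ref{crepant} in \S5. Bundles on twisted chains were used by Martens--Thaddeus \cite{MT} and Solis \cite{So} to complete stacks of $\G$-bundles, and our rules build on their idea. The shape of \eqref{graphsum} is that of the Givental--Teleman graph sums \cite{Te} and of the Feynman rule proved for the quintic in \cite{CGL}.

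\section{Quasimap classes at $\ke=0$}

\subsection{Quotients}\label{quotients}
We assume that $W$ has lci singularities and that $W^{ss}=W^s$ is smooth and nonempty. The action on $W^s$ need not be free. The stack $X$ is proper over the affine quotient $X_0$. If $X_0$ is not a point we assume, as in \cite{CK1}, that a torus commuting with $\G$ acts on $W$ with proper fixed locus in $X_0$. Cohomology then means localized equivariant cohomology.

Let $H$ be the rational cohomology of the rigidified inertia stack of $X$. Odd classes are allowed, with the usual signs. Let $\Delta\in H\ot H$ be the inverse of the Chen--Ruan pairing. It is the class of the graph of the inversion map, multiplied by the order $\mathbf r$ of the sector \cite{AGV}. We use it to identify $H$ with its dual. The ring $\Lambda$ consists of the series $\sum a_\beta q^\beta$, with $\beta\in\mathrm{Hom}(\mathrm{Pic}\,\fX,\QQ)$, which have finitely many terms with $\beta(L_\theta)\le d$ for each $d$.

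Quasimaps depend only on $X\subset\fX$ and the line bundle $L_\theta$. If $\G\subset\G'$ are reductive, then $\fX=[(\G'\times^\G W)/\G']$, and $\G'\times^\G W$ is affine and lci. To define rules we may therefore assume that {\it $\G$ is a product of general linear groups}; tori are included. A $\G$-bundle $\cE$ is then a tuple of vector bundles.

Choose an equivariant closed embedding of $W$ in a representation $V$, and a finite-dimensional subrepresentation $U^\vee$ of its ideal which generates the ideal. Since $W$ is affine and $\G$ is reductive, the surjection $U^\vee\ot\cO_W\to N^\vee_{W/V}$ splits equivariantly. Thus $N_{W/V}$ is a direct summand of $U\ot\cO_W$. We write $V_\cE$ and $U_\cE$ for the associated bundles.

\subsection{Bundles on chains}
Let $xy=t$ be a node of a family of curves $C\to S$. A factorization $t=\prod_{i=0}^mt_i^{r_i}$ defines an {\it expansion} $c:\widetilde C\to C$. It is obtained by gluing the charts $[\{x_iy_i=t_i\}/\mu_{r_i}]$ along $y_{i-1}^{r_{i-1}}x_i^{r_i}=1$, with $x=x_0^{r_0}$ and $y=y_m^{r_m}$. Intrinsically $t$ and the $t_i$ are sections of line bundles, and an invertible $t_i$ can be dropped. Where all $t_i$ vanish, the node is replaced by a twisted chain $Z=Z_1\cup\dots\cup Z_m$ with special points $p_0,\dots,p_m$. If $m=0$ then $Z=p_0$.

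Expansions form an algebraic stack with \'etale charts $S\times_{\mathcal A}\mathcal A^{m+1}$, where $\mathcal A=[\bA^1/\CC^*]$; see \cite{ACFW}. It is flat of relative dimension zero over $S$, and an isomorphism over $t\ne0$. The same is true of the stack of {\it folded} expansions. These have parameters $(t_0,\dots,t_m,t_m,\dots,t_0)$, and the identification of opposite parameters is part of the data. This notion does not depend on an ordering of the two branches.

Suppose that all indices equal $r$. A sequence $\eta=(\eta_0,\dots,\eta_m)$ in $\frac1r\ZZ$ defines a line bundle $L_\eta$. On the $i$th chart it has a generator $f_i$ such that $x_i^{r\eta_i}f_i$ is $\mu_r$-invariant, and the gluing is
$$x_i^{r\eta_i}f_i=y_{i-1}^{-r\eta_{i-1}}f_{i-1}.$$
Adding one integer to all the $\eta_i$ does not change $L_\eta$. Exchanging the branches reverses the sequence and changes its sign. Where $t_i$ is invertible, $\eta_i$ is dropped.

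Call a vector bundle $F$ on $\widetilde C$ {\it neutral} along $Z$ if $H^1(Z,F)=0$ and no nonzero section of $F|_Z$ vanishes at both $p_0$ and $p_m$.

\begin{Lemma}\label{neutral}
$(i)$ If $F$ is neutral, then near the node $R^1c_*F=0$, and $c_*F$ is flat over $S$, commutes with base change, and has torsion-free fibres.

$(ii)$ If all $\eta_i$ lie in one interval $[k,k+1]$ with $k\in\ZZ$, then $L_\eta$ is neutral.
\end{Lemma}

\begin{proof}
$(i)$ On the fibre, the first condition gives $R^1c_*F=0$ and the second says that $c_*F$ has no torsion. Push-forward to the coarse curve is exact, so the rest is cohomology and base change \cite[Corollary 1.5]{Kn}.

$(ii)$ We may take $k=0$ and $m\ge1$. On $Z_i$ consider the monomials
$$x_i^{r(\eta_i-j)}f_i=y_{i-1}^{r(j-\eta_{i-1})}f_{i-1},\qquad j\in\ZZ.$$
Those with $\eta_{i-1}\le j\le\eta_i$ form a basis of $H^0$. Those with $\eta_i<j<\eta_{i-1}$ form a basis of $H^1$, which therefore vanishes. The monomial $j=0$ is regular exactly when $\eta_{i-1}=0$, and it is then nonzero at $p_{i-1}$. The monomial $j=1$ is regular exactly when $\eta_i=1$, and it is then nonzero at $p_i$.

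Evaluate $\bigoplus_iH^0(Z_i,L_\eta)$ at the points
$$\{p_i:i<m,\ \eta_i=0\}\cup\{p_i:i>0,\ \eta_i=1\},$$
taking the difference of the two values at an interior node. This map is triangular for each $j$, hence bijective. The displayed set contains every interior node at which $L_\eta$ has an invariant section. Surjectivity therefore gives $H^1(Z,L_\eta)=0$, and injectivity gives the second condition.
\end{proof}

\subsection{Rules}\label{rules}
The nodes at which base-points are to be allowed will be called {\it red}.

\begin{Def}\label{rule}
A {\it rule} consists of an index $r$, a choice between folded and unfolded expansions with all indices $r$, and a finite list of $\G$-bundles on chains, closed under reversal. A pair $(\widetilde C,\cE)$ is {\it admissible} if the restriction of $\cE$ to the chain over each red node is on the list. We require:
\begin{enumerate}
\item[(R1)] Admissibility is an open condition in families.
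\item[(R2)] For $\cE$ on the list, $V_\cE$ is neutral and $H^1(Z,U_\cE)=0$.
\item[(R3)] Let $C$ be a twisted curve over a discrete valuation ring $R$, with some untwisted connected components of its singular locus coloured red. An admissible pair on the complement of the red nodes of the closed fibre extends over $C$ after an extension of $R$. The extension is unique up to a unique isomorphism.
\end{enumerate}
\end{Def}

\begin{EG}\label{quasistable}
Let $\G=\CC^*$ and let $W$ be the cone over a complete intersection in projective space. Take $r=1$, unfolded expansions, and the sequences $(0)$ and $(0,1)$. A node is then either kept or replaced by one $\PP^1$ of degree one. Admissible pairs are equivalent, by $c_*$, to flat families of rank one torsion-free sheaves \cite{EP}. Such families extend uniquely across nodes of the closed fibre, so this is a rule. It gives the $\delta=\infty$ stability of \cite{ChK}.
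\end{EG}

\begin{Prop}\label{exist}
Every pair $(W,\G)$ has a rule.
\end{Prop}

\begin{proof}
Let $\ZZ^N$ be the cocharacter lattice of the diagonal torus and $\cW$ the Weyl group. Put $\widetilde\cW=\ZZ^N\rtimes\cW$. Choose a finite $\cW$-invariant set $\Xi$ of nonzero weights which contains the coordinates, the roots, and the nonzero weights of $V$ and $U$. The hyperplanes $\xi=k$, for $\xi\in\Xi$ and $k\in\ZZ$, cut $\RR^N$ into polytopes. We call these and their faces {\it cells}.

Choose a rational {\it centre} in the relative interior of each cell, equivariantly for $\widetilde\cW$ and for $-1$. Barycentres will do. Let $r$ be a common denominator. The centres $\eta_i$ of the flags of cells $F_0\subsetneq\dots\subsetneq F_m$ span the simplices of a triangulation of $\RR^N$. Our list consists of the split bundles $\cE_\eta$ on folded chains with
$$\eta=(\eta_0,\dots,\eta_m,\eta_m,\dots,\eta_0).$$
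It is finite up to isomorphism and closed under reversal. Each $\xi\in\Xi$ maps a cell into an interval $[k,k+1]$. By Lemma \ref{neutral}, the bundles $\cE$, $\mathrm{ad}\,\cE$, $V_\cE$ and $U_\cE$ are neutral. This gives (R2).

Suppose that $\cE|_Z\cong\cE_\eta|_Z$ in one fibre of a family. The isomorphism extends to a homomorphism on the two branches. By Lemma \ref{neutral}$(i)$, applied factor by factor to $\mathcal Hom(\cE_\eta,\cE)$, it extends over an \'etale neighbourhood of the node, and it is invertible near $Z$. So {\it an admissible bundle is locally isomorphic to $\cE_\eta$}. Nearby fibres correspond to subflags, which gives (R1).

For (R3), suppose first that the generic fibre is smooth. We may take $R$ complete with algebraically closed residue field. Let $v$ be its valuation and $\varpi$ a uniformizer. A red node is a singularity $xy=\varpi^\ell$. There, every reflexive module is uniquely a sum of modules of rank one, and the class group is $\ZZ/\ell$, generated by the branch $x=\varpi=0$. A $\G$-bundle on the punctured neighbourhood is therefore classified by a point of $\frac1\ell\ZZ^N$ modulo $\widetilde\cW$. This point is unchanged by extension of $R$.

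In $L_\eta$ we have $x_i^{r\eta_i}f_i=t_i^{r\eta_i}y_i^{-r\eta_i}f_i$. Following a generator from one branch to the other shows that the point attached to the folded bundle $\cE_\eta$ is
\begin{equation}\label{bary}
\sum_iv(t_i)\eta_i\Big/\sum_iv(t_i),\qquad\text{where}\quad\ell=2r\sum_iv(t_i).
\end{equation}
Every point of $\QQ^N$ is interior to exactly one simplex. After a ramified extension, its barycentric coordinates determine positive integers $v(t_i)$ as in \eqref{bary}. This proves existence.

Two extensions have the same flag up to $\widetilde\cW$ and the same $v(t_i)$. So their curves agree, and both bundles are locally isomorphic to the same $\cE_\eta$. The identification away from the node, and its inverse, are then sections of $c_*\mathrm{ad}\,\cE_\eta$. This sheaf has depth two at the node by Lemma \ref{neutral}, so both sections extend uniquely.

For the general case, work over the smooth stack of twisted curves with a set of red untwisted nodes. Let $\fB$ be the stack of admissible pairs. Let $\fF$ be the stack of tuples of torsion-free sheaves which are locally free away from the red nodes. Lemma \ref{neutral} gives a morphism $c_*:\fB\to\fF$. It is of finite type, because the list is finite and, on the components not contracted by $c$, the bundle $\cE$ differs from $c^*c_*\cE$ by a modification of bounded length.

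A family in $\fF$ on the complement of the red nodes of the closed fibre has a unique extension in $\fF$, namely its direct image. Indeed, the direct image is coherent and has depth two at these nodes. So (R3) is the valuative criterion for $\fB\to\fF$. The stack $\fB$ is smooth, and smooth curves are dense in it. The valuative criteria for separatedness and properness need only be tested on rings whose generic point lies in a dense open substack \cite{St}. The first case therefore implies the general one.
\end{proof}

\subsection{Quasimaps from coloured curves}
Fix a rule. A {\it coloured curve} is a family $C\to S$ of pointed nodal curves, possibly disconnected, in which each marking and each connected component of the singular locus is red or blue. The base is a Deligne--Mumford stack of finite type.

An expansion $c:\widetilde C\to C$ is made as follows. Red nodes are expanded as the rule prescribes, and blue nodes with arbitrary indices. A blue marking is moved to the end of a possibly empty twisted chain and may become a gerbe. Red markings are left alone. The stack $\fE$ of expansions is flat of relative dimension zero over $S$. Components not contracted by $c$ are called {\it core} components.

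A {\it quasimap from $C$} is an expansion together with a map $u:\widetilde C\to\fX$ such that, on each geometric fibre,
\begin{itemize}
\item the $\G$-bundle is admissible;
\item the generic point of each component outside the red chains maps to $X$;
\item the nodes and markings over blue points map to $X$, and $u$ is representable there;
\item $L_\theta$ has positive degree on each component of a blue chain.
\end{itemize}
Isomorphisms cover the identity of $C$. Let $Q(C,\beta)$ be the stack of quasimaps of class $\beta$. It is open in the stack of maps over $\fE$.

For the universal curve over $\oM_{g,n}$ with everything blue, this stack is $Q^{0+}_{g,n}(X,\beta)$. With everything red, it is by definition $Q^0_{g,n}(X,\beta)$. The next statement completes the proof of Theorem \ref{main}$(i)$.

\begin{Prop}\label{proper}
The stack $Q(C,\beta)$ is Deligne--Mumford and proper over $S\times X_0$. For each $d$ it is nonempty for only finitely many $\beta$ with $\beta(L_\theta)\le d$. The obstruction theory $(R\pi_*u^*\mathbb T_\fX)^\vee$ relative to $\fE$ is perfect.
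\end{Prop}

\begin{proof}
On a red chain the bundle comes from a finite list, so $u$ varies there in a bounded family. On every other component $L_\theta$ has nonnegative degree. Hence all degrees, and the lengths of the blue chains, are bounded in terms of $d$. The blue indices are bounded by the orders of the stabilizers in $X$. Quasimaps of bounded degree from smooth curves are bounded \cite[\S3.2]{CKM}. To treat a twisted component, pull back to a finite flat cover by an untwisted curve, and note that a bundle is a direct summand of the push-forward of its pull-back. This proves boundedness.

Take a discrete valuation ring over $S\times X_0$ and a quasimap on the generic fibre. Away from the red nodes of the closed fibre, the limit exists and is unique by the argument of \cite[\S4]{CKM} and \cite[\S2.4]{CCK}. One takes the stable map limit in $X\times C$ of the rational map, with its base-points marked. One keeps only the chains over blue points, and extends across the remaining smooth points by the Hartogs lemma \cite[Lemma 4.3.2]{CKM}.

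At the red nodes, (R3) extends the curve and the bundle uniquely. The sheaf $c_*V_\cE$ has depth two there by (R2), so the section extends uniquely too. It takes values in $W$ by flatness. This proves properness. The stabilizers are affine and proper, hence finite.

The complex $\mathbb T_\fX$ is $[\mathfrak g\to V\to N_{W/V}]$ in degrees $-1,0,1$. The group $H^{-1}(\widetilde C,u^*\mathbb T_\fX)$ vanishes because stabilizers are finite. We have $H^2(\widetilde C,u^*\mathbb T_\fX)=H^1(\mathcal K)$, where $\mathcal K=\mathcal H^1(u^*\mathbb T_\fX)$. The sheaf $\mathcal K$ is supported on the red chains and finitely many points, so $c_*\mathcal K$ has finite support. It is a quotient of $U_\cE$, so $R^1c_*\mathcal K=0$ by (R2). Thus $H^1(\mathcal K)=0$.
\end{proof}

\subsection{Quasimap classes}
Insert a class from $H$ at each blue marking and a class from $H^*(\fX)$ at each red marking. Given a cycle on $S$, take its flat pull-back to $\fE$ and then its virtual pull-back \cite{M} to $Q(C,\beta)$. Cap with the insertions, push forward to $S$, and sum with weights $q^\beta$. We call this operation $\Omega(C)$.

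When $S$ is smooth, $\Omega(C)$ also denotes its value on $[S]$, an element of $H^*(S)\ot\Lambda$. The two colourings of the universal stable curve give $\Omega^{0+}_{g,n}$ and $\Omega^0_{g,n}$.

\begin{Lemma}\label{axioms}
$(i)$ The operation $\Omega(C)$ commutes with proper push-forward and lci pull-back in $S$. Over smooth bases the class $\Omega(C)$ is compatible with all pull-backs, and it is multiplicative in disjoint unions.

$(ii)$ Suppose that $C$ is obtained from $C^\nu$ by gluing two blue markings into a blue node. Then $\Omega(C)$ is $\Omega(C^\nu)$ with $\Delta$ inserted at these markings.

$(iii)$ Let $S$ be smooth. Let $C'\to C$ be an untwisted expansion of blue nodes which is an isomorphism over a dense open subset of $S$. Colour the new nodes blue. Then $\Omega(C')=\Omega(C)$.
\end{Lemma}

\begin{proof}
$(i)$ The stacks and the obstruction theory commute with base change, and a disjoint union gives a fibre product. The claims are the functorial properties of virtual pull-back; see \cite{M} and \cite[Appendix B]{BS}.

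$(ii)$ This is the degeneration argument of \cite{Li}. The stack of expansions of the node is locally given by $\prod t_i^{r_i}=0$, and its fundamental cycle is $\sum r_i[t_i=0]$. Over the branch $t_i=0$, cut the curve at $p_i$. The result is a quasimap from $C^\nu$ whose two evaluations are inverse to each other. The cut is made at a node mapping to $X$, so the obstruction theories compare exactly as in the splitting axiom \cite[\S5.3]{AGV}. The multiplicity $r_i$ is the factor $\mathbf r$ in $\Delta$.

$(iii)$ We follow \cite{B}. Let $\fE'$ parametrize an expansion $\widetilde C'$ of $C'$ together with a representable contraction $\varphi$ to an expansion $\widetilde C$ of $C$, such that no component is contracted both to $\widetilde C$ and to $C'$. This stack is \'etale over the stack of expansions of $C'$, since it only records which components are contracted. It is proper over $\fE$, being a space of twisted stable maps to $\widetilde C\times_CC'$. By flatness over $S$, the map $\fE'\to\fE$ is birational.

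A quasimap from $C'$ is a constant map to $X$ on each new component of degree zero. Contracting these components gives $Q(C',\beta)=Q(C,\beta)\times_\fE\fE'$. The obstruction theories agree because $R\varphi_*\cO=\cO$. The claim follows, since virtual pull-back commutes with proper push-forward.
\end{proof}

By $(i)$ and finite-dimensional approximation, $\Omega(C)$ is also defined when $S$ is the quotient of a smooth variety by a torus.

\section{Genus zero theory}

\subsection{The leg and edge terms}\label{PE}
The {\it tube} is the family $(\PP^1,0,\infty)$ over $B\CC^*$, with both markings blue. We read its class as an operator on $H$, from $0$ to $\infty$. It depends on the cotangent class $z$ at $\infty$. Arguments with tubes of the following kind are familiar from \cite{O}.

\begin{Lemma}\label{tube}
The class of the tube is the identity.
\end{Lemma}

\begin{proof}
Blow up $\PP^1\times\bA^1$ at $(\infty,0)$ and colour the new node blue. This is an equivariant degeneration of one tube into two. By Lemma \ref{axioms} the operator is idempotent. Constant maps contribute the identity, and all other terms have positive degree, so the operator is also invertible.
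\end{proof}

Now colour $0$ red and $\infty$ blue. The class of this family is the {\it leg term} $\sP(z)$.

Two-pointed genus zero curves which are smooth, or have a single node separating the markings, form the stack $\mathfrak D=[\bA^1/(\CC^*)^2]$. Its cohomology is $\QQ[z,w]$, where $z,w$ are the cotangent classes at the markings. The nodal divisor has class $z+w$. Colour the markings blue and the node red, and let $\sK(z,w)\in H^{\ot2}\ot\Lambda[[z,w]]$ be the resulting class. Away from the nodal divisor the family is the tube, so $\sK(z,-z)=\Delta$. We define the {\it edge term} by
\begin{equation}\label{edge}
\sK(z,w)=\Delta+(z+w)\,\sE(z,w).
\end{equation}

\subsection{Computation by localization}
This subsection is not used in the proofs. Let $\sS(z)$ be the $S$-operator of the $(0+)$-theory at $t=0$, as in \cite{CK0,CCK}. Apply virtual localization \cite{GP} for the rotations of the core components. The chain at a blue marking contributes the factor $\sS^\star(-z)=\sS(z)^{-1}$. Hence $\sS(z)\sP(z)\alpha$ and $(\sS(z)\ot\sS(w))\sK$ are the contributions of the fixed loci without blue chains. The first is the small $I$-function with $\alpha$ inserted at the base-point. The second is its analogue for a base-point at a node.

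\begin{EG}
Let $X\subset\PP^N$ be a complete intersection of degrees $l_j$, with the rule of Example \ref{quasistable}. Write $I_{sm}=\sum q^dI_d(z)$, and let $h$ be the hyperplane class. If the node is kept, only constant maps are fixed, and they give $\Delta$.

Otherwise the core components have base-points of orders $d_1,d_2$ at the ends of a chain of degree one. The fibres of the line bundle there have classes $D_1=h\ot1+d_1z$ and $D_2=1\ot h+d_2w$. The parameters $t_0,t_1$ have weights $z+D_1-D_2$ and $w+D_2-D_1$, and they satisfy $t_0t_1=0$. Each equation of degree $l$ imposes $l-1$ further conditions on the chain. Therefore
\begin{multline*}
(\sS(z)\ot\sS(w))\sK=\Delta+(z+w)\sum_{d_1,d_2\ge0}q^{d_1+d_2+1}\,I_{d_1}(z)\ot I_{d_2}(w)\\
\times\frac{\prod_j\prod_{0<k<l_j}\big(kD_1+(l_j-k)D_2\big)}{(z+D_1-D_2)(w+D_2-D_1)} .
\end{multline*}
\end{EG}

\section{Virtual classes and the wall $\ke=0$}\label{wall}

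\subsection{Overview}
To prove \eqref{graphsum} we build a coloured curve over a degeneration of $\oM_{g,n}$. Over the general fibre it is the red universal curve. The components of the special fibre are indexed by stable graphs. Over each of them the curve splits along blue nodes into vertices, legs and edges. The argument uses nothing about $\Omega$ beyond Lemmas \ref{axioms} and \ref{tube}, and it will be applied again in \S5.

\subsection{The degeneration}
Let $M'_{g,n}\to\oM_{g,n}$ be obtained by extracting a square root $\tau_e$ of the smoothing parameter $t_e$ of each node. It is a smooth proper Deligne--Mumford stack, birational to $\oM_{g,n}$. Let $s$ be a coordinate on $\PP^1$. The ideal $\prod_e(\tau_e,s)$ is globally defined on $M'_{g,n}\times\PP^1$. Let $B$ be its blow-up.

Locally, $B$ is given by the equations $\tau_e\rho'_e=s\rho_e$, with one point $[\rho_e:\rho'_e]\in\PP^1$ for each node. Indeed, this locus is a fibre product of flat families over the $s$-line, so it is the closure of its part over $s\ne0$. If $m_e$ is the equation of the $e$th exceptional divisor, then
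$$\tau_e=m_e\rho_e,\qquad s=m_e\rho'_e .$$

Pull the universal stable curve back to $B$ and modify it in two ways.
\begin{itemize}
\item Expand each node, without twisting, using the three parameters $(m_e,\rho_e^2,m_e)$, whose product is $t_e$. Colour the middle node red and the outer nodes blue. This is symmetric in the branches, so it is globally defined.
\item Blow up each marking over $s=0$. Colour the new node blue and the marking red.
\end{itemize}
Call the result $C_B$. Over $s=1$ the $m_e$ are invertible, so $C_B$ is the red universal curve.

The fibre $s=0$ is locally a product of the nodal curves $m_e\rho'_e=0$ with a smooth factor. In particular it is reduced. A local branch is given by $m_e=0$ for $e$ in some set of nodes, and $\rho'_e=0$ for the others.

For a stable graph $\Gamma$ with edge set $E$, let $M'_\Gamma$ be the $\mu_2^E$-gerbe over $\prod_vM'_{g_v,n_v}$ of square roots of the smoothing line bundles of the edges. Let $B_\Gamma\to M'_\Gamma$ be the $(\PP^1)^E$-bundle with coordinates $[\rho_e:\rho'_e]$. It maps with degree $|\Aut\Gamma|$ onto a component of the special fibre. Hence
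\begin{equation}\label{fibres}
[s=1]=\sum_\Gamma\frac{1}{|\Aut\Gamma|}[B_\Gamma]\qquad\text{in }A_*(B).
\end{equation}

\subsection{Proof of Theorem \ref{main}$(ii)$}
Apply $\Omega(C_B)$ to \eqref{fibres} and push forward to $\oM_{g,n}$. By Lemma \ref{axioms}$(i)$, the left side gives $\Omega^0_{g,n}$.

Over $B_\Gamma$, the outer nodes at the edges of $\Gamma$ persist, and so do the nodes next to the markings. Cut along them using Lemma \ref{axioms}$(ii)$. There are three kinds of pieces.

At a vertex we get the universal curve over $M'_{g_v,n_v}$. At each of its nodes $\rho'_e=0$, so $\rho_e$ is invertible and the node is replaced by two blue nodes. By Lemma \ref{axioms}$(iii)$ this piece contributes $\Omega^{0+}_{g_v,n_v}$.

At a leg we get a $\PP^1$ with one red and one blue marking. The node has smoothing parameter $s$, so the cotangent class at the blue marking is $-\psi_i$. The contribution is $\sP(-\psi_i)\alpha_i$.

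At an edge we get a family pulled back from $\mathfrak D$. The outer nodes have parameter $m_e$ and the middle node has parameter $\rho_e^2$. Writing brackets for first Chern classes, we have
$$z=-\psi'_e-[m_e],\qquad w=-\psi''_e-[m_e],\qquad z+w=2[\rho_e].$$
By \eqref{edge}, the contribution is $\Delta+2[\rho_e]\,\sE(z,w)$.

Push forward along the $e$th $\PP^1$-bundle. All other factors are pulled back from its base, so the term $\Delta$ gives zero. The divisor $\rho_e=0$ is a section. On it $\rho'_e$ is invertible, so $[m_e]=0$. The edge therefore contributes $2\,\sE(-\psi'_e,-\psi''_e)$. Finally, $M'_\Gamma$ has degree $2^{-|E|}$ over $\prod_v\oM_{g_v,n_v}$, which cancels the factors $2$. This proves \eqref{graphsum}. \qed

\begin{Rmk}
One may keep the markings blue and omit their blow-ups. The same proof then gives \eqref{graphsum} with insertions from $H$ and with $\sP$ replaced by the identity. Composing two graph sums adds their edge terms, so this version is inverted by replacing $\sE$ with $-\sE$. No information is lost by allowing base-points at nodes.
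\end{Rmk}

\subsection{The dilaton equation}

\begin{Lemma}\label{dilaton}
For $g\ge2$ and $\pi:\oM_{g,1}\to\oM_g$, we have
$$\pi_*\big(\psi_1\,\Omega^0_{g,1}(1)\big)=(2g-2)\,\Omega^0_{g,0}.$$
\end{Lemma}

\begin{proof}
Let $\Sigma\subset\oM_{g,1}$ be the locus where the marking lies on a rational component with exactly three special points. Away from $\Sigma$ the universal curve is pulled back from $\oM_g$, and a red marking with insertion $1$ has no effect. So $\Omega^0_{g,1}(1)-\pi^*\Omega^0_{g,0}$ is pushed forward from $\Sigma$. It is killed by $\psi_1$, which vanishes on $\Sigma$.
\end{proof}

\section{Proof of Theorem \ref{crepant}}

\subsection{Overview}
The quotients $X_\pm$ are fixed components of Thaddeus's master space $Y$ \cite{Th}. For dimension reasons, the invariants of $Y$ are Laurent polynomials in two of the Novikov variables, $q_+$ and $q_-$. We isolate the contributions of $X_\pm$ by projectors, and show that these are exchanged by changing the sign of $\sqrt{1+4q_+q_-}$.

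Recovering the higher genus theory of a fixed component from polynomiality on a larger space is an idea of \cite{FL,CGL}. Master spaces are used for genus zero birational comparisons in \cite{I}.

\subsection{The master space}\label{master}
Since $X_0$ is a point, $W$ has a single closed orbit. An equivariant line bundle agrees with a character on this orbit. The isomorphism extends to $W$ by reductivity, and it stays invertible because its zero locus misses the closed orbit. So we may regard classes as rational cocharacters, and $\det T_W$ is given by a character $\kappa$. By assumption $\gamma(\kappa)=0$.

Choose a character $\chi$ with $\gamma(\chi)=1$. After scaling $\theta_0$ we may take $\theta_\pm=\theta_0\pm\chi$. Let $\G\times\CC^*$ act on $W\times\CC^2$, where the coordinates $a,b$ have weights $\sa=(0,1)$ and $\sfb=(\chi,1)$. Let $\fY$ be the quotient stack. For the character $\theta_0+\sa+\sfb$, the semistable locus is
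$$\{a\ne0,\ W^{ss}(\theta_+)\}\cup\{b\ne0,\ W^{ss}(\theta_-)\}\cup\{ab\ne0,\ W^{ss}(\theta_0)\}.$$
It is smooth. The connected stabilizer of a point of $W^{ss}(\theta_0)$ lies in the image of $\gamma$, so all stabilizers on this locus are finite. Its quotient $Y$ is thus a proper target as in \S\ref{quotients}.

Let $\bS=\CC^*$ scale $b$, with equivariant parameter $\lambda$. The fixed locus has three parts:
$$Y_+=\{b=0\}=X_+,\qquad Y_-=\{a=0\}=X_-,\qquad Y_0\subset\{ab\ne0\}.$$
We work $\bS$-equivariantly and then {\it set $\lambda=1$}. Let $\sa,\sfb$ also denote the equivariant Chern classes of the line bundles $L_a,L_b$ with sections $a,b$. Thus $\sfb-\sa=\chi+1$. The class $h=\sa+\sfb$ has weights $1,0,-1$ on $Y_+,Y_0,Y_-$.

For $W$, take a rule from Proposition \ref{exist} with $\chi\in\Xi$. For $W\times\CC^2$, use $\Xi\cup\{\sa,\sfb\}$. Since $\chi\in\Xi$, each cell upstairs projects onto a cell downstairs. Take as its centre the midpoint of its fibre over the centre of that cell. Use one index $r$ for both rules.

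A class on $Y$ consists of a class $\beta$ for $\G$ and the degrees $d_a,d_b$ of $L_a,L_b$, with $d_b-d_a=\beta(\chi)$. We record it by the monomial
$$q^{\bar\beta}q_+^{d_b}q_-^{d_a},\qquad\bar\beta=\beta-\beta(\chi)\gamma .$$
The exponents have a common denominator. ``Polynomial'' will allow these fractional exponents.

\begin{Lemma}\label{poly}
In $\Omega^{0+,Y}_{g,n}$, $\sP^Y$ and $\sK^Y$, only finitely many $\bar\beta$ with bounded $\bar\beta(\theta_0)$ occur. The coefficient of each $q^{\bar\beta}z^iw^j$ is a Laurent polynomial in $q_\pm$. On a curve without red nodes $\bar\beta(\theta_0)\ge0$, and equality forces $\bar\beta=0$ and $d_a,d_b\ge0$.
\end{Lemma}

\begin{proof}
Every point of $Y$ is semistable for $\theta_0+\sa$, for $\theta_0+\sfb$, and for all characters of the wall near $\theta_0$. These characters therefore have nonnegative degree on each component outside the red chains. The red chains contribute a bounded amount. This proves the first and last claims, and it shows that $d_a,d_b$ are bounded below for fixed $\bar\beta$.

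The virtual dimension is $\bar\beta(\kappa)+d_a+d_b$ plus a bounded term. For fixed nonlocalized insertions and large $d_a+d_b$, the equivariant push-forward has negative cohomological degree, so it vanishes. Such insertions span the state space at $\lambda=1$.
\end{proof}

\subsection{Labels}
The core components of an $\bS$-fixed quasimap map generically to $Y^\bS$, because isomorphisms cover the identity of $C$. Each core component thus has a {\it label} $\sigma\in\{+,0,-\}$. Call the quasimap {\it matched} if the two core branches at every red node have the same label.

In a family of fixed quasimaps, the nonspecial points of $C$ which map to $Y$ form an open set, dense in each fibre. The label is locally constant on it. Under specialization, each component therefore inherits the label of the component of which it is a limit. It follows that the label of the core component at a marking is locally constant. So is the property of being matched, since a red node which is smoothed has equal labels on its two sides.

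By the localization theorem, an open and closed subset of the fixed locus defines an idempotent in localized equivariant cohomology. Define $\Theta^\pm(C)$ by inserting the idempotent of the matched quasimaps whose red markings all have label $\pm$. These idempotents are compatible with base change and with gluing at blue nodes. They equal $1$ when nothing is red. The argument of \S\ref{wall} therefore applies:
\begin{equation}\label{theta}
\Theta^\pm_{g,n}\text{ is the graph sum \eqref{graphsum} formed from }\Omega^{0+,Y},\ \sP^\pm,\ \frac{\sK'-\Delta}{z+w}.
\end{equation}
Here $\Theta^\pm_{g,n}$ is the class of the red universal curve, $\sP^\pm$ is the leg term with label $\pm$, and $\sK'$ is the matched part of $\sK^Y$.

Let $\Pi_\sigma(z)$ be the class of the tube with label $\sigma$. By Lemma \ref{tube}, $\sum_\sigma\Pi_\sigma=\id$. Put $D=q_+\partial_{q_+}+q_-\partial_{q_-}$.

\begin{Lemma}\label{proj}
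The $\Pi_\sigma$ are mutually orthogonal projectors, and
$$\sP^\pm=\Pi_\pm\sP^Y,\qquad\sK'=\sum_\sigma\big(\Pi_\sigma(z)\ot\Pi_\sigma(w)\big)\sK^Y.$$
There is an operator $\sA(z)$, with the finiteness properties of Lemma \ref{poly}, such that
\begin{equation}\label{ode}
zD\,\Pi_\sigma=[\Pi_\sigma,\sA].
\end{equation}
\end{Lemma}

\begin{proof}
Prescribe the label $\sigma$ at a blue marking, and bubble off a tube there as in Lemma \ref{tube}. On the special fibre the condition concerns only the tube. So prescribing this label amounts to composing with $\Pi_\sigma$. This gives the first assertions.

For $j=0,\infty$, put $h_j=\pi_*(u^*h\cdot c^*[j])$ on the moduli space of the tube. Since $[0]-[\infty]=z$, we have $h_0-h_\infty=z(d_a+d_b)$. Let $\sA_j$ be the unlabelled tube with $h_j$ inserted. The proof of Lemma \ref{poly} applies to it.

When the tube breaks in two, $h_0$ comes from the first piece and $h_\infty$ from the second. In each case prescribe the label on the other piece. This gives
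$$zD\,\Pi_\sigma=\Pi_\sigma\sA_0-\sA_\infty\Pi_\sigma .$$
Summing over $\sigma$ shows that $\sA_0=\sA_\infty$.
\end{proof}

\subsection{The projectors are conjugate}
Put $\delta=\sqrt{1+4q_+q_-}=1+\cdots$. Let $\cR$ be the ring of Laurent series in $q_\pm$ generated by the Laurent polynomials, by $\delta$, and by the inverses of polynomials with nonzero constant term. It has an involution $\delta\mapsto-\delta$, which we call {\it conjugation}. The derivation $D$ preserves $\cR$ and commutes with conjugation.

\begin{Lemma}\label{conj}
The coefficient of each $q^{\bar\beta}z^i$ in $\Pi_\sigma$ is a matrix over $\cR$. Conjugation exchanges $\Pi_+$ with $\Pi_-$ and fixes $\Pi_0$.
\end{Lemma}

\begin{proof}
Give $q^{\bar\beta}z^i$ the weight $\bar\beta(\theta_0)+i$, and denote parts of weight zero by a bar. We first determine $\overline\Pi_\sigma$.

At $z=0$, let $\sM(\alpha)$ be the tube with $\alpha\in H^*_\bS(\fY)$ inserted at a point $p\ne0,\infty$. It does not depend on $p$. Placing two insertions on the two halves of a broken tube shows that $\sM$ is a ring homomorphism. The same argument shows that $\sM(\alpha)$ commutes with $\Pi_\sigma(0)$, and that their product is the labelled tube with $\alpha$ inserted. Since $[0]=[p]$ at $z=0$, we have $\sA(0)=\sM(h)$.

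We need two relations. The class $\sa\sfb$ at $p$ is the Euler class cutting out the locus $a(p)=b(p)=0$. Twisting $L_a$ and $L_b$ by $\cO(-p)$ identifies this locus with the moduli space in which $d_a,d_b$ are lowered by one. The obstruction theories differ by $L_a|_p\oplus L_b|_p$. Hence
\begin{equation}\label{hecke}
\sM(\sa\sfb)=q_+q_-\,\id .
\end{equation}

The second relation is
\begin{equation}\label{nilp}
\overline\sM(\chi)^k\,\overline\Pi_\pm=0\qquad\text{for }k>\dim X_\pm .
\end{equation}
By symmetry we treat the label $+$. Take a fixed component with $\bar\beta=0$. Cut each blue chain at the first node, if any, beyond which $b$ is not identically zero. Such a node persists over the fixed component, since its smoothing has nonzero weight. By the usual description of fixed loci \cite{GP}, the fixed virtual class is a Gysin pull-back of a product. One factor is the virtual class of quasimaps from the tube to $\{b=0\}=\fX\times[\CC/\CC^*]$.

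In this factor the zeros of $a$ are unordered light markings. Forgetting them is a base change of a flat map of stacks of curves. So its virtual class is pulled back from a space of quasimaps from the tube to $X_+$, whose class is a multiple of $\gamma$. That space has virtual dimension at most $\dim X_+$, because $\gamma(\kappa)=0$. The class $\chi$ at $p$ is pulled back from it too. This proves \eqref{nilp}.

Now $h^2=(1+\chi)^2+4\sa\sfb$. By \eqref{hecke} and \eqref{nilp}, the operator $\overline\sA{}^2-\delta^2$ is nilpotent on the image of $\overline\Pi_\pm$. At $q_+=q_-=0$, the operator $\overline\sA$ is multiplication by $h$, with eigenvalues $1,0,-1$ on the three images. So its characteristic polynomials on these images are
$$(t-\delta)^{n_+},\qquad\phi(t),\qquad(t+\delta)^{n_-},$$
where $\phi$ is a power of $t$ at $q_+=q_-=0$.

The matrix $\overline\sA$ has polynomial entries. Conjugating its characteristic polynomial gives $n_+=n_-$, and it follows that $\phi$ has polynomial coefficients. The elements $\delta$ and $\phi(\pm\delta)$ are units of $\cR$, since their norms have nonzero constant term. By the Chinese remainder theorem, the $\overline\Pi_\sigma$ are polynomials in $\overline\sA$ over $\cR$, and conjugation permutes them as claimed.

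Let $\Pi'$ be the part of $\Pi_\sigma$ of some positive weight. Equation \eqref{ode} and the equation $\Pi_\sigma^2=\Pi_\sigma$ express
$$[\Pi',\overline\sA]\qquad\text{and}\qquad\Pi'-\overline\Pi_\sigma\Pi'-\Pi'\,\overline\Pi_\sigma$$
in terms of $\sA$ and the parts of $\Pi_\sigma$ of smaller weight. Write $\Pi'$ in block form for the image and kernel of $\overline\Pi_\sigma$. The second expression determines the diagonal blocks. The first determines the off-diagonal blocks over $\cR$, since the characteristic polynomials of $\overline\sA$ on the image and kernel have unit resultant. This recursion commutes with conjugation, and the lemma follows by induction on the weight.
\end{proof}

By \eqref{theta} and Lemmas \ref{poly}, \ref{proj} and \ref{conj}, we obtain the following.

\begin{Cor}\label{conjtheta}
The coefficients of $q^{\bar\beta}$ in $\Theta^+_{g,n}$ and $\Theta^-_{g,n}$ take values in $H^*(\oM_{g,n})\ot\cR$ and are conjugate.
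\end{Cor}

\subsection{The contributions of $X_\pm$}
Fix $n\ge1$ and homogeneous $\alpha_i\in H^*_\G(W)$. Shifting $\beta$ by a multiple of $\gamma$ multiplies both $f_\pm$ by the same power of $x$, so we may assume $\beta=\bar\beta$. By Proposition \ref{proper}, $f_+$ is a Laurent series in $x$ and $f_-$ is one in $1/x$. Since $\gamma(\kappa)=0$, all their coefficients have the same cohomological degree.

\begin{Lemma}\label{leading}
In that degree, the coefficient of $q^{\bar\beta}$ in $\Theta^\pm_{g,n}(\alpha_1,\dots,\alpha_n)$ is
$$(\pm\delta)^{g-1}f_\pm(\zeta_\pm),\qquad\zeta_+=\frac{2q_+}{1+\delta},\qquad\zeta_-=\frac{2q_+}{1-\delta}=-\frac{1+\delta}{2q_-}.$$
\end{Lemma}

\begin{proof}
Consider the sign $+$. The curve is connected and has a red marking, so all core components have label $+$. Since $L_b$ is neutral, $b$ vanishes identically. The fixed locus in question is therefore the union of the spaces $Q'$ of quasimaps to $\fX\times[\CC/\CC^*]$, with $\G$-class $\bar\beta+k\gamma$ and $\deg L_a=d\ge0$. The Novikov monomial is $q^{\bar\beta}q_+^k(q_+q_-)^d$. The virtual normal bundle is $R\pi_*L_b$, with weight $1$. Its inverse Euler class is $c(-R\pi_*L_b)$, and the degree we want comes from the term $c_d$.

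Let $\fB$ be the smooth stack of admissible $\G$-bundles of this class over $\oM_{g,n}$. Let $\fH$ parametrize admissible $(\G\times\CC^*)$-bundles of the given degrees, with a section $a$ which is nonzero on every core component. The complex $R\pi_*L_a$ gives $\fH$ a virtual class of dimension $\dim\fB+d$.

Forgetting $L_a$ sends a flag of cells to a flag with repetitions, and it sends centres to centres. Contract the components between repeated entries by multiplying the corresponding $t_i$. The $\G$-bundle descends, since it is locally of the form $\cE_\eta$. This defines a morphism $\fH\to\fB$.

This morphism is proper. Over a discrete valuation ring, extend $(L_a,a)$ away from the nodes by taking the closure of the divisor. Then use (R3) and (R2) for $W\times\CC^2$. The result maps to the given point of $\fB$, by the uniqueness in (R3) for $W$.

Sections of $V_\cE$ descend along the contraction. So
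$$Q'=Q^0_{g,n}(X_+,\bar\beta+k\gamma)\times_\fB\fH,$$
with compatible obstruction theories. The push-forward of $c_d(-R\pi_*L_b)\cap[\fH]^\vir$ has the dimension of $\fB$, so it can be computed over the dense locus of smooth curves. It equals $\nu_d[\fB]$, where
$$\nu_d=\int_{\mathrm{Sym}^dC}c\big(-R\pi_*L(\mathcal D)\big),\qquad\deg L=k,$$
and $\mathcal D$ is the universal divisor. By virtual pull-back, $Q'$ contributes $\nu_d\,\Omega^{0,X_+}_{g,n,\bar\beta+k\gamma}$.

Let $\xi$ be the class of the divisors containing a given point, and let $\vartheta$ be the theta class. The standard formulas \cite[Chapter VIII]{ACGH} are
$$c\big(R\pi_*L(\mathcal D)\big)=(1+\xi)^{k+d+1-g}e^{-\vartheta/(1+\xi)},\qquad\int\xi^{d-j}\frac{\vartheta^j}{j!}=\binom gj .$$
They give
$$\nu_d=\operatorname{Res}_{\xi=0}\frac{(1+\xi)^{-k}(1+2\xi)^g\,d\xi}{\big(\xi(1+\xi)\big)^{d+1}} .$$
Substituting $q_+q_-=\xi(1+\xi)$, so that $\delta=1+2\xi$, we find
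$$\sum_d\nu_d\,(q_+q_-)^d=\delta^{g-1}\Big(\frac{2}{1+\delta}\Big)^k .$$
This proves the formula for the sign $+$.

For the sign $-$, exchange $a$ and $b$, and put $d=\deg L_b$. The monomial is $q^{\bar\beta}q_-^{-k}(q_+q_-)^d$, and $k$ is replaced by $-k$ in $\nu_d$. The normal bundle has rank $d-k+1-g$ and weight $-1$, so the term $c_d$ acquires the sign $(-1)^{k+g-1}$. The total factor is $(-\delta)^{g-1}\zeta_-^k$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{crepant}}
Let $n\ge1$. By Corollary \ref{conjtheta} and Lemma \ref{leading}, the series $f_+(\zeta_+)$ and $f_-(\zeta_-)$ lie in $H^*(\oM_{g,n})\ot\cR$ and are conjugate.

In an element of $\cR$, the coefficient of each power of $q_-$ is a rational function of a root of $q_+$. The coefficient of $q_-^0$ in $f_+(\zeta_+)$ is $f_+(q_+)$, which has integral exponents. So $f_+$ is rational. Write $F_2f_+=F_1$, with polynomials $F_1,F_2$ and with $F_2$ scalar and nonzero.

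The elements $\zeta_\pm$ of $\cR$ are conjugate. Conjugating the identity $F_2(\zeta_+)f_+(\zeta_+)=F_1(\zeta_+)$ therefore gives
$$F_2(\zeta_-)f_-(\zeta_-)=F_1(\zeta_-).$$
Setting $q_+=0$, so that $\zeta_-=-1/q_-$, we obtain $F_2f_-=F_1$. This proves the theorem for $n\ge1$. The case $n=0$ follows from Lemma \ref{dilaton}. \qed

\subsection{Remarks on the scope of the results}
By \eqref{graphsum}, the classes $\Omega^0_{g,n}$ depend on the rule only through the genus zero series $\sE$. Our identities hold in the cohomology of $\oM_{g,n}$; we do not claim a refinement to a space of quasimaps to projective space.

Theorem \ref{main} needs only the standing assumptions, while Theorem \ref{crepant} needs more. Its proof uses that $\G$ is a torus and that $W^{ss}(\theta_0)$ is smooth to obtain a smooth Deligne--Mumford master space. It uses crepancy in Lemmas \ref{poly}, \ref{conj} and \ref{leading}. Non-abelian and discrepant GIT walls are not treated here.

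\end{document}
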